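\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\Dcap}{\overset{\frown}{\mathcal{D}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\kd}{\mathrm{Kdim}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Gen}{\mathrm{Gen}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\begin{document}
\title{Coadmissible $\mathcal D$-modules are coherent}
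\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the sheaf $\Dcap$ of infinite order differential operators on a smooth $p$-adic rigid analytic space is coherent, and that its coadmissible modules are exactly the coherent ones. Locally they even have finite resolutions by finitely generated projective modules. This follows from a general position theorem for generators of modules over Fr\'echet--Stein algebras with few two-sided ideals. Applying the same theorem to distribution algebras, we show that every admissible locally analytic representation of finite length is strongly admissible, for $\mathrm{GL}_n(F)$ and for every other $p$-adic reductive group with simple adjoint group.
\end{abstract}

\tableofcontents

\section{Introduction}

Ardakov and Wadsley \cite{AW19} attached to a smooth rigid analytic space $X$ a sheaf $\Dcap_X$ of differential operators of infinite order. It is the non-archimedean counterpart of the sheaf $\mathcal D^\infty$ of Sato, Kawai and Kashiwara \cite{SKK}, and its equivariant modules on flag varieties describe locally analytic representations of $p$-adic groups \cite{Ar}. The rings of sections of $\Dcap_X$ are not noetherian. The theory has therefore been built on the \emph{coadmissible} modules of Schneider and Teitelbaum \cite{ST03}, which are certain projective limits of finitely generated modules over Banach algebras and serve as a substitute for coherent modules. To our knowledge it has remained open whether $\Dcap_X$ is a coherent sheaf of rings, and whether coadmissible modules are locally finitely generated.

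The commutative model of $\Dcap(X)$ is the ring of analytic functions on the cotangent bundle. It has many coadmissible modules that are not finitely generated: take skyscraper sheaves of growing rank at points going to infinity. We show that nothing of this kind survives quantization in characteristic zero. Our main result (Theorems \ref{chart} and \ref{sheaf}) says the following for smooth $X$ of dimension $d$.
\begin{enumerate}[$(i)$]
\item The sheaf of rings $\Dcap_X$ is coherent.
\item A $\Dcap_X$-module is coadmissible if and only if it is coherent.
\item Locally, a coadmissible module of rank $r$ is generated by $r+2d+1$ sections, and it has a resolution of length at most $2d$ by finitely generated projective modules.
\end{enumerate}

The closest earlier result is Z\'abr\'adi's theorem \cite[Thm.\ 3.10]{Z} that the \emph{projective} coadmissible modules over a distribution algebra are finitely generated, which extends work of Gruson \cite{G}. We take from it the following idea. A bound on the Krull dimension that is the same for all the Banach algebras in the projective system bounds the number of generators at each level. It also allows generators at one level to be approximated by generators at the next, so that one can pass to the limit. In \cite{Z} both steps rest on stable freeness and elementary matrices. We obtain them for arbitrary modules from the scarcity of two-sided ideals, by adapting Stafford's argument for completely faithful modules \cite{St76}. The corrections made in that argument can be taken arbitrarily small. Hence generating tuples are dense, as in Rieffel's notion of topological stable rank \cite{Ri}, and Baire's theorem performs the passage to the limit (Theorem \ref{general}).

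In the last two sections we turn to locally analytic representations. Such a representation is \emph{admissible} if its dual is coadmissible over the distribution algebra of a compact open subgroup, and \emph{strongly admissible} if the dual is moreover finitely generated. Strong admissibility is known for smooth representations of finite length \cite{ST01}, for the locally analytic vectors of admissible Banach representations \cite{ST03}, and for the representations that Orlik and Strauch \cite{OS} build from smooth representations of finite length. We prove it for all admissible representations of finite length of a reductive group with simple adjoint group (Theorem \ref{strong}). The extra ingredient is a control theorem for closed two-sided ideals of distribution algebras (Theorem \ref{control}).

\section{Preliminaries and notation}

Let $K$ be a field of characteristic $0$, complete for a non-trivial non-archimedean absolute value. We assume that $K$ is discretely valued or has positive residue characteristic; these are the settings of \cite{AW19} and \cite{Ar}. We write $o_K\supset\fm_K$ for the valuation ring and its maximal ideal, put $k=o_K/\fm_K$, and fix $0\neq\pi\in\fm_K$. Modules are left modules unless stated otherwise.

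A \emph{Fr\'echet--Stein algebra} is a limit $A=\varprojlim_{n\geq1}A_n$ of noetherian Banach $K$-algebras along flat maps with dense image. A finitely generated $A_n$-module has a canonical Banach topology, in which every submodule is closed. An $A$-module $M$ is \emph{coadmissible} if all the modules $M_n:=A_n\otimes_AM$ are finitely generated and $M=\varprojlim M_n$. We use the following facts from \cite[\S3]{ST03}, whose proofs work over any complete $K$.
\begin{enumerate}[$(a)$]
\item The coadmissible modules form an abelian subcategory of all $A$-modules. It contains the finitely presented modules, and $M\mapsto M_n$ is exact on it.
\item A coadmissible $M$ is a Fr\'echet space with dense image in each $M_n$. A submodule is coadmissible if and only if it is closed. Finitely generated submodules, and sums of two closed submodules, are closed. Surjections of coadmissible modules are open.
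\item If $I$ is a closed two-sided ideal, then $A/I=\varprojlim A_n/A_nI$ is a Fr\'echet--Stein algebra.
\end{enumerate}
Let $C\to C'$ be a homomorphism with dense image into a noetherian Banach algebra, and let $I$ be a two-sided ideal of $C$. Then $C'I$ is the closure of the image of $I$. In particular it is a two-sided ideal. We use this without further comment.

The Krull dimension $\kd N$ of a module is the deviation of its poset of submodules \cite[Ch.\ 6]{MR}. Thus the zero module has dimension $-1$, and for $j\geq0$ we have $\kd N\leq j$ if and only if in every descending chain of submodules almost all factors have dimension at most $j-1$. A finitely generated module has dimension at most that of the ring. For commutative noetherian rings one recovers the usual Krull dimension.

\section{Generators of coadmissible modules}

\subsection{Reduction and the Krull dimension}

For discretely valued $K$ the next lemma is the usual comparison with a graded ring, as in \cite[Lemma 3.6]{Z}. For general $K$ the noetherian property is treated in \cite[\S4.1]{Ar}.

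\begin{lem}\label{kdim}
Let $\mathcal B$ be a $\pi$-adically complete flat $o_K$-algebra such that $\mathcal B/\pi\mathcal B$ is a finitely generated commutative $o_K$-algebra. Then $\mathcal B[1/\pi]$ is noetherian, and $\kd\,\mathcal B[1/\pi]\leq\dim\mathcal B/\fm_K\mathcal B$.
\end{lem}
\begin{proof}
Send a left ideal $I$ of $\mathcal B[1/\pi]$ to the image of $I\cap\mathcal B$ in $\mathcal B/\fm_K\mathcal B$. It is enough to see that this map preserves strict inclusions; right ideals are handled in the same way. So let $I\subseteq J$ have the same image.

Write $\mathcal B/\pi\mathcal B$ as a quotient of $P=(o_K/\pi)[y_1,\dots,y_t]$. Let $\tilde I\subseteq\tilde J\subseteq P$ be the preimages of the reductions of $I\cap\mathcal B$ and $J\cap\mathcal B$. Choose $g_1,\dots,g_u\in\tilde I$ lifting a Gr\"obner basis of their common image in $k[y_1,\dots,y_t]$. The non-invertible coefficients of the $g_i$ generate a nilpotent ideal of $o_K/\pi$, and modulo this ideal one can divide by the $g_i$. Hence the standard monomials span $P/(g_1,\dots,g_u)$.

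The module $P/\tilde J$ is flat over the local ring $o_K/\pi$, because $\mathcal B/(J\cap\mathcal B)$ is torsion-free. The standard monomials are linearly independent in it modulo $\fm_K$, so by flatness they are linearly independent. It follows that $\tilde J=(g_1,\dots,g_u)$.

Lift the images of the $g_i$ to $G_i\in I\cap\mathcal B$. Then $J\cap\mathcal B=\sum\mathcal BG_i+\pi(J\cap\mathcal B)$. Iterating and using completeness we get $J\cap\mathcal B=\sum\mathcal BG_i$, so $J=I$.
\end{proof}

\subsection{Elements in general position}

In this subsection $A=\varprojlim A_n$ is a nonzero Fr\'echet--Stein algebra, and $s$ is an integer with $\kd A_n\leq s$ for all $n$. We fix a closed two-sided ideal $\fa$ such that
\begin{equation}\label{heart}
\text{every nonzero closed two-sided ideal of $A$ contains }\fa .
\end{equation}
We call $A$ \emph{topologically simple} if one can take $\fa=A$.

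The \emph{rank} $\rk(M)$ of a coadmissible module is the largest $r$ such that $A^r$ embeds into $M$. It is finite: such an embedding induces $A_n^r\hookrightarrow M_n$, so $r$ is bounded by the uniform dimension of $M_n$ for any one $n$ with $A_n\neq0$. Comparing uniform dimensions also gives $\rk(A)=1$. A free submodule of a quotient can be lifted, so $\rk(M/M')+\rk(M')\leq\rk(M)$ for closed submodules $M'$.

For a given $b$, let $\Gen_n(M)\subseteq M^b$ be the set of tuples whose image generates $M_n$. We say that $M$ is \emph{generically $b$-generated} if $\Gen_n(M)$ is dense in $M^b$ for every $n$. This property passes from $b$ to all larger integers.

\begin{lem}\label{baire}
The sets $\Gen_n(M)$ are open. If $M$ is generically $b$-generated, then the tuples generating $M$ are dense in $M^b$.
\end{lem}
\begin{proof}
A small perturbation of a surjection $A_n^b\to M_n$ of Banach spaces is surjective, which gives the first claim. By Baire's theorem $\bigcap_n\Gen_n(M)$ is dense. For a tuple in this intersection the cokernel $C$ of $A^b\to M$ is coadmissible, and $C_n=0$ for all $n$. Hence $C=0$.
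\end{proof}

Now fix $n$. For $j\geq-1$ let $\mathcal S_j$ be the category of finitely generated $A_n$-modules having a finite filtration in which each factor is killed by $\fa$ or has Krull dimension at most $j$. These are Serre subcategories, and $\mathcal S_s$ contains all finitely generated modules. For coadmissible $M$ let $\delta(M)$ be the least $j$ with $M_n\in\mathcal S_j$. The next lemma is modelled on \cite{St76}.

\begin{lem}\label{step}
Let $M$ be coadmissible with $\delta(M)\geq0$, let $\Lambda\subseteq M$ be an open $o_K$-submodule, and let $m\in M$. There exists $m'\in m+\Lambda$ with
\[
\rk(M/Am')+\delta(M/Am')<\rk(M)+\delta(M).
\]
\end{lem}
\begin{proof}
Neither $\rk$ nor $\delta$ increases in a quotient. If some $m'\in m+\Lambda$ has zero annihilator, then the rank drops and we are done. So assume that
\begin{equation}\label{tors}
\text{every element of $m+\Lambda$ has nonzero annihilator in $A$.}
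\end{equation}
Put $j=\delta(M)$. By the definition of the Krull dimension, every object of $\mathcal S_j$ is artinian in the quotient category $\mathcal S_j/\mathcal S_{j-1}$. It is also noetherian there, so it has a finite length $\ell$. For a coadmissible $N$ with $\delta(N)\leq j$ write $\ell(N)=\ell(N_n)$. This function is additive in short exact sequences, and it vanishes exactly when $\delta(N)<j$.

Keeping $j$ fixed, we show by induction on $\ell(M)$ that \eqref{tors} implies $\ell(M/Am')=0$ for some $m'\in m+\Lambda$. If $\ell(M)=0$, take $m'=m$. Otherwise choose a closed submodule $N\subseteq M$ for which $\ell(N)$ is positive and as small as possible. Condition \eqref{tors} holds for the images of $m$ and $\Lambda$ in $M/N$. By induction there is $m''\in m+\Lambda$ with
\begin{equation}\label{top}
\ell\bigl(M/(Am''+N)\bigr)=0 .
\end{equation}

Let $L\neq0$ be the annihilator of $m''$. It is a closed left ideal, so $Ly$ is a coadmissible submodule of $N$ for every $y\in N$. Consider the submodule
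\[
S=\sum_{y\in N}(Ly)_n\subseteq N_n .
\]
It is closed and contains the image of $LAN$. By \eqref{heart} the closure of $LA$ contains $\fa$, and $N$ has dense image in $N_n$. Hence $\fa N_n\subseteq S$, and so $\ell(S)=\ell(N)>0$. Since $N_n$ is noetherian, $S$ is the sum of finitely many of the $(Ly)_n$. Thus $\ell(Ly)>0$ for some $y\in N$, and the minimality of $\ell(N)$ gives $\ell(N/Ly)=0$.

Multiplying $y$ by a nonzero scalar does not change $Ly$, so we may assume $y\in\Lambda$. Put $m'=m''+y$. Then $Am'\supseteq Lm'=Ly$. Therefore the image of $N$ in $M/Am'$ is a quotient of $N/Ly$ and has length $0$. The quotient of $M/Am'$ by this image is the module in \eqref{top}. We conclude that $\ell(M/Am')=0$.
\end{proof}

We arrive at the general result on which the rest of the paper is based.

\begin{thm}\label{general}
Let $M$ be a coadmissible $A$-module and let $b\geq\rk(M)+s+1$. If $M/\overline{\fa M}$ is generically $b$-generated, then so is $M$.
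\end{thm}
\begin{proof}
Fix $n$, and let $W\subseteq M^b$ be open and nonempty. The preimage of $\Gen_n(M/\overline{\fa M})$ in $M^b$ is open and dense. So its intersection with $W$ contains a set $\prod_{i=1}^b(m_i+\Lambda)$, where $\Lambda$ is an open $o_K$-submodule of $M$.

We choose $m_i'\in m_i+\Lambda$ one after another, by applying Lemma \ref{step} to $M/\sum_{l<i}Am_l'$. Once $\delta$ has reached $-1$ we simply take $m_i'=m_i$. The sum $\rk+\delta$ starts at a value at most $b-1$, and it is non-negative as long as $\delta\geq0$. So $\delta$ does reach $-1$ in at most $b$ steps.

This means that $C=(M/\sum Am_i')_n$ is killed by a power of the ideal $A_n\fa$. On the other hand the $m_i'$ generate $(M/\overline{\fa M})_n$, so $C=A_n\fa\cdot C$. Hence $C=0$, and $W$ meets $\Gen_n(M)$.
\end{proof}

\begin{cor}\label{simplecase}
Suppose that $A$ is topologically simple. Then every coadmissible module $M$ is finitely presented and can be generated by $\rk(M)+s+1$ elements. The ring $A$ is left coherent. If in addition all $A_n$ have global dimension at most $g$, then $M$ has a resolution of length at most $g$ by finitely generated projective $A$-modules.
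\end{cor}
\begin{proof}
The bound follows from Theorem \ref{general} with $\fa=A$ and from Lemma \ref{baire}. The kernel of a surjection $A^b\to M$ is coadmissible, hence finitely generated too. Finitely generated left ideals are coadmissible, so $A$ is left coherent. Repeating the argument gives a resolution of $M$ by free modules of finite rank.

For the last statement let $N$ be the $g$th syzygy in this resolution. Every $N_n$ is projective. Choose an exact sequence $0\to N'\to A^b\to N\to0$, and let $S_n$ be the set of $A_n$-linear sections of $A_n^b\to N_n$. It is an affine space over the Banach space $\Hom_{A_n}(N_n,N_n')$.

As $N_{n+1}$ is finitely generated and projective, this Banach space consists of finite sums of maps $v\mapsto f(v)y$, where $y\in N_n'$ and $f$ is induced by a linear form on $N_{n+1}$. Each $y$ can be approximated by elements of $N'_{n+1}$. So the continuous maps $S_{n+1}\to S_n$ have dense image. By the Mittag-Leffler theorem for complete metric spaces, $\varprojlim S_n$ is nonempty. Any of its elements splits $A^b\to N$.
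\end{proof}

\section{Differential operators of infinite order}

We call an affinoid $X=\mathrm{Sp}\,R$ a \emph{chart} if it is connected and smooth of dimension $d$, and if $\Omega^1_X$ has a basis of the form $dx_1,\dots,dx_d$ with $x_i\in R$. Every smooth rigid space has an admissible covering by charts. The dual derivations $\partial_1,\dots,\partial_d$ commute with each other.

Choose an affine formal model $\mathcal R\subset R$, and rescale the $x_i$ so that $\partial_i(\mathcal R)\subseteq\mathcal R$. For $n\geq1$ put $\xi_i=\pi^n\partial_i$ and
\[
D_n=D_n(X)=\Bigl\{\sum_{\alpha\in\mathbb N_0^d}a_\alpha\xi^\alpha\ :\ a_\alpha\in R,\ a_\alpha\to0\Bigr\}.
\]
This is a Banach algebra, with multiplication determined by $[\partial_i,a]=\partial_i(a)$. Its elements can equally be written with coefficients on the right.

We recall the following from \cite[\S\S6, 8, 9]{AW19} and, for non-discrete valuations, from \cite[\S\S3, 4]{Ar}. The algebra $\Dcap(X)=\varprojlim D_n$ is Fr\'echet--Stein. There is an exact functor $\Loc$ from coadmissible $\Dcap(X)$-modules to $\Dcap_X$-modules, which sends $\Dcap(X)$ to $\Dcap_X$ and satisfies $\Gamma(X,\Loc M)=M$. On any smooth space, a sheaf of $\Dcap$-modules is called coadmissible if it is locally of the form $\Loc M$. It is then of this form on every chart.

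\subsection{The Banach algebras $D_n$}

For the polydisc the simplicity in the next lemma is due to Pangalos \cite{Pg}.

\begin{lem}\label{simple}
The ring $D_n$ is simple, and $\kd D_n\leq2d$. The algebra $\Dcap(X)$ is topologically simple.
\end{lem}
\begin{proof}
The series with coefficients in $\mathcal R$ form a subring of $D_n$ whose reduction modulo $\pi$ is the commutative polynomial ring $(\mathcal R/\pi)[\xi_1,\dots,\xi_d]$. As $\mathcal R/\fm_K\mathcal R$ has dimension $d$, Lemma \ref{kdim} gives $\kd D_n\leq2d$.

Let $I\neq0$ be a two-sided ideal of $D_n$. Identify $D_n$ as a Banach space with the commutative affinoid domain $R\langle\xi_1,\dots,\xi_d\rangle$, writing coefficients on the left. Left multiplication by $R$ and right multiplication by $\xi_i$ become the commutative multiplications. Since $I$ is closed, it is an ideal of this commutative ring. Moreover, for $P=\sum a_\alpha\xi^\alpha$ we have
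\[
[\partial_i,P]=\sum\partial_i(a_\alpha)\xi^\alpha,\qquad [P,x_i]=\pi^n\,\frac{\partial P}{\partial\xi_i}.
\]
So $I$ is stable under a basis of the vector fields on the smooth affinoid $\mathrm{Sp}\,R\langle\xi\rangle$. A nonzero function on this affinoid vanishes to finite order at each point. As $K$ has characteristic $0$, one of its iterated derivatives is nonzero at that point. Thus $I$ lies in no maximal ideal of $R\langle\xi\rangle$, and $I=D_n$.

Finally, if $I$ is a nonzero closed two-sided ideal of $\Dcap(X)$, then $D_nI=D_n$ for all $n$. Hence $I=\varprojlim D_nI=\Dcap(X)$.
\end{proof}

Bode \cite{Bo2} has studied the finer property of Auslander regularity for these rings. We only need a uniform bound on the global dimension, which can be proved directly.

\begin{lem}\label{gldim}
The global dimension of $D_n$ is at most $2d$.
\end{lem}
\begin{proof}
Write $D=D_n$, and write $c_0(-)$ for the space of null sequences. For a finitely generated right $D$-module $L$ we have $L\otimes_Dc_0(D)=c_0(L)$, as one sees from a finite presentation. The functor $c_0$ is exact on Banach spaces, so $c_0(D)$ is flat. Let $N$ be a finitely generated $D$-module. It is a Banach space of countable type, hence finite-dimensional or isomorphic to $c_0(K)$. Therefore $D\hot_KN$ is flat over $D$.

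Since $X$ is smooth, $R$ has a resolution $P_\bullet$ of length $d$ by finitely generated projective $R\hot_KR$-modules. As right Banach $R$-modules the $P_i$ are direct summands of $c_0(R)$, so this resolution splits continuously over $R$. It follows that $P_\bullet\hot_RN$ is a resolution of $N$ by direct summands of finite powers of $R\hot_KN$. On underlying Banach spaces the functor $D\hot_R-$ is $K\langle\xi\rangle\hot_K-$, so it is exact. Applying it, we see that $D\hot_RN$ has flat dimension at most $d$.

The formulas
\[
\theta_i(P\otimes y)=P\xi_i\otimes y-P\otimes\xi_iy\qquad(1\leq i\leq d)
\]
define commuting $D$-linear endomorphisms of $D\hot_RN$. Under the identification $D\hot_RN=N\langle t_1,\dots,t_d\rangle$ they become $t_i-\xi_i$, where $\xi_i$ acts on $N$. The operators $\xi_i$ commute and are power-bounded. So the substitution $t_i\mapsto t_i-\xi_i$ is an automorphism of this Banach space which carries multiplication by $t_i$ to $\theta_i$. Hence the Koszul complex of the $\theta_i$ is a resolution of $N$. Thus $N$ has flat dimension at most $2d$. As $D$ is noetherian, this bounds its projective dimension too.
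\end{proof}

\subsection{Coherence}

\begin{thm}\label{chart}
Let $X$ be a chart of dimension $d$. The ring $\Dcap(X)$ is coherent, and a module over it is coadmissible if and only if it is finitely presented. Such a module $M$ is generated by $\rk(M)+2d+1$ elements, and it has a resolution of length at most $2d$ by finitely generated projective modules. Every closed left ideal is generated by $2d+2$ elements.
\end{thm}
\begin{proof}
By Lemmas \ref{simple} and \ref{gldim}, Corollary \ref{simplecase} applies with $s=g=2d$. A closed left ideal has rank at most $1$. Right coherence follows from left coherence by means of the anti-automorphism that fixes $R$ and sends $\partial_i$ to $-\partial_i$.
\end{proof}

As usual, a sheaf of modules is called coherent if it is locally finitely generated and the relations among any finitely many local sections are locally finitely generated.

\begin{thm}\label{sheaf}
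Let $X$ be a smooth rigid analytic space of dimension $d$ over $K$. Then $\Dcap_X$ is a coherent sheaf of rings. For a $\Dcap_X$-module $\mathcal M$ the following are equivalent.
\begin{enumerate}[$(i)$]
\item $\mathcal M$ is coadmissible.
\item $\mathcal M$ is coherent.
\item $\mathcal M$ is locally finitely presented.
\item Locally, $\mathcal M$ has a resolution of length at most $2d$ by direct summands of free modules of finite rank.
\end{enumerate}
\end{thm}
\begin{proof}
On a chart, any map $\Dcap^{\,b}\to\Loc M$ is obtained by applying $\Loc$ to its global sections. Since $\Loc$ is exact, the kernel and the cokernel of such a map are coadmissible. In particular $(iii)$ implies $(i)$. Theorem \ref{chart} and the exactness of $\Loc$ show that $(i)$ implies $(iv)$. Each of $(ii)$ and $(iv)$ implies $(iii)$.

Now let $\mathcal M$ be coadmissible. Then $\mathcal M$ and all its local sheaves of relations are coadmissible, hence locally finitely generated. So $(i)$ implies $(ii)$. This applies in particular to $\mathcal M=\Dcap_X$.
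\end{proof}

Over a discretely valued field, global finite presentation does not require coordinates.

\begin{cor}
If $K$ is discretely valued and $X$ is any smooth affinoid, then every coadmissible $\Dcap(X)$-module is finitely presented.
\end{cor}
\begin{proof}
We may assume that $X$ is connected. By \cite{Bo1}, the facts recalled at the start of this section hold for $X$. The Banach algebras are now the completed enveloping algebras of $\pi^n\mathcal L$, where $\mathcal L$ is a finitely generated Lie lattice of vector fields over a formal model $\mathcal R$. For $n\geq1$ their natural integral forms are commutative modulo $\pi$, and there they are generated by a number of elements independent of $n$. Lemma \ref{kdim} thus bounds their Krull dimensions uniformly. By Corollary \ref{simplecase} it remains to check that $\Dcap(X)$ is topologically simple.

Let $I$ be a closed two-sided ideal. Cover $X$ by finitely many rational subdomains $Y$ that are charts. The left ideal $L=D_n(Y)I$ is stable under right multiplication by the functions and vector fields on $X$. If $f\in\mathcal O(X)$ is invertible on $Y$, the chain $L\subseteq Lf^{-1}\subseteq Lf^{-2}\subseteq\cdots$ is stationary, so $Lf^{-1}=L$. These elements generate a dense subalgebra of $D_n(Y)$, so $L$ is two-sided. By Lemma \ref{simple}, the restriction of $\Loc I$ to $Y$ is $0$ or $\Dcap_Y$. As $X$ is connected, the same alternative holds for all $Y$. Hence $I=0$ or $I=\Dcap(X)$.
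\end{proof}

\section{Two-sided ideals in distribution algebras}

From now on $K$ is a finite extension of $\mathbb Q_p$, with $|p|=p^{-1}$. Let $\fh$ be a simple Lie algebra over $\mathbb Q_p$, not necessarily absolutely simple. Put $\fg=K\otimes_{\mathbb Q_p}\fh$. Let $U=U(\fg)$, with standard filtration $F_iU$ and centre $Z$. In this section we assume that the semisimple Lie algebra $\fg$ is split.

Fix a $\mathbb Z_p$-Lie lattice $\fh_0\subset\fh$, and put $H=\exp(p^2\fh_0)$ and $H_m=\exp(p^{m+2}\fh_0)$. The uniform group $H$ acts faithfully on $\fh$, written $x\mapsto h(x)$. It preserves $\fh_0$ and every two-sided ideal of $U$.

For $m\geq1$ let $U_m$ be the completion of $U$ with respect to the lattice $o_K\otimes U(p^m\fh_0)$. The maps $U_{m+1}\to U_m$ are flat, and the exponential series maps $H_m$ into $U_m^\times$. The distribution algebra has the Fr\'echet--Stein presentation
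\begin{equation}\label{crossed}
D:=D(H,K)=\varprojlim_m D_{(m)},\qquad D_{(m)}=\bigoplus_{h\in H/H_m}U_m\delta_h .
\end{equation}
Here $\delta_hx=h(x)\delta_h$, and $\delta_h$ is identified with its exponential series when $h\in H_m$. See \cite[\S\S6.2, 6.5]{Ar} and also \cite[\S10]{AW13}. As $D_{(m)}$ is finite over $U_m$, Lemma \ref{kdim} gives $\kd D_{(m)}\leq\dim\fh$.

Let $J$ be a prime ideal of infinite codimension in $U$ such that $J\cap Z$ has finite codimension in $Z$. Put $B=U/J$ and $B_m=U_m/U_mJ$, and write $\|\cdot\|_m$ for the quotient norm. The maps $B_{m+1}\to B_m$ are again flat. We need two classical facts.
\begin{enumerate}[$(a)$]
\item Every simple $\fg$-module has finite multiplicity in $B$ under the adjoint action \cite{Ko}.
\item The ring $B$ has finite length as a bimodule over itself \cite[Kap.\ 6]{Ja}.
\end{enumerate}
Since $B$ is prime, $(b)$ shows that it has a smallest nonzero two-sided ideal $E=J^+/J$, and that $E^2=E$. The space $E$ is infinite-dimensional, because $B$ acts faithfully on it.

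\subsection{Completed enveloping algebras}

Stanciu \cite{Sta} describes primitive ideals in affinoid enveloping algebras by geometric methods. We can afford to lower the level by a constant, and this permits an elementary argument.

\begin{lem}\label{algebraic}
There is an integer $c\geq1$ with the following property. For every $m$ and every two-sided ideal $\fc$ of $B_{m+c}$, the ideal $B_m\fc$ is zero or contains the image of $E$.
\end{lem}
\begin{proof}
Let $Z$ act on $B_m$ through the adjoint action. Since $\ad(\fh_0)$ preserves the unit ball, each element of $Z$ has operator norm bounded independently of $m$. We first construct isotypic projectors in $Z$ whose norms grow at most exponentially.

Let $\Phi$ be the root system and $\varrho$ the half sum of the positive roots. For a dominant integral weight $\lambda$ put
\[
\Sigma(\lambda)=\{\langle\lambda+\varrho,\alpha^\vee\rangle:\alpha\in\Phi\},\qquad|\lambda|=\max\Sigma(\lambda),
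\]
and let $z(\lambda)$ be the scalar by which $z\in Z$ acts on the simple module of highest weight $\lambda$. By the Harish-Chandra isomorphism there are elements $z_j\in Z$, depending polynomially on $j\in\mathbb Z$, with
\[
z_j(\lambda)=\prod_{\alpha\in\Phi}\bigl(j-\langle\lambda+\varrho,\alpha^\vee\rangle\bigr).
\]
Their operator norms are bounded independently of $j$ and $m$. Fix also finitely many generators of $Z$ whose values are polynomials in the coordinates of $\lambda$ with integer coefficients. For $N\geq|\lambda|$ define
\[
T_{\lambda,N}=\prod_{\substack{1\leq j\leq N\\ j\notin\Sigma(\lambda)}}\frac{z_j}{z_j(\lambda)}\ \cdot\prod_{\substack{\mu\neq\lambda\\ \Sigma(\mu)\subseteq\Sigma(\lambda)}}\frac{w_\mu-w_\mu(\mu)}{w_\mu(\lambda)-w_\mu(\mu)},
\]
where $w_\mu$ is one of the generators with $w_\mu(\lambda)\neq w_\mu(\mu)$. Then $T_{\lambda,N}(\lambda)=1$, and $T_{\lambda,N}(\mu)=0$ for all other $\mu$ with $|\mu|\leq N$.

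The denominator of the first product divides $((2N)!)^{2|\Phi|}$, so its $p$-adic valuation is $O(N)$. The second product has a bounded number of factors, and their denominators are nonzero integers of size polynomial in $N$. Hence $\|T_{\lambda,N}\|\leq C^N$ on $B_m$, with $C\geq1$ independent of $\lambda$, $N$ and $m$.

Choose an integer $c_1$ such that all highest weights in $F_iU$ satisfy $|\lambda|\leq N_i:=c_1(i+1)$. Then choose $c$ with $p^c>C^{c_1}$. By the Poincar\'e--Birkhoff--Witt expansion, the image $u\in B_m$ of an element of $\fc$ can be written as
\[
u=\sum_{i\geq0}u_i,\qquad u_i\in F_iB,\qquad\|u_i\|_m=O(p^{-ci}).
\]
Let $u_{i,\lambda}$ be the $\lambda$-isotypic component of $u_i$. It is $T_{\lambda,N_i}u_i$ if $|\lambda|\leq N_i$, and zero otherwise. So $\|u_{i,\lambda}\|_m=O(C^{N_i}p^{-ci})$, which tends to $0$ uniformly in $\lambda$. Therefore $u=\sum_\lambda u_\lambda$ with $u_\lambda=\sum_iu_{i,\lambda}$.

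The same estimate applies to $T_{\lambda,N_i}\sum_{l>i}u_l$. It gives $u_\lambda=\lim_iT_{\lambda,N_i}u$, so $u_\lambda$ lies in the closed two-sided ideal $B_m\fc$. It also lies in the image of $B$, because the $\lambda$-isotypic part of $B$ is finite-dimensional. If $B_m\fc\neq0$, then $u_\lambda\neq0$ for some $u$ and $\lambda$. The preimage of $B_m\fc$ in $B$ is then a nonzero ideal, so it contains $E$.
\end{proof}

\begin{lem}\label{outer}
Let $H'\subseteq H$ be an open subgroup. For all sufficiently large $m$ and all $h\in H\setminus H'$, there is no injective map of $B$-bimodules $E\to B_m\delta_h$.
\end{lem}
\begin{proof}
We begin by choosing bases of the $B_m$. The ideal $\gr J\cap S(o_K\otimes\fh_0)$ has finitely many homogeneous generators. Lift them to elements $g_j\in J$ of the same degrees $d_j$. For a large $m_1$, all the elements $p^{m_1d_j}g_j$ lie in $U(\fl)$, where $\fl=o_K\otimes p^{m_1}\fh_0$. Then $\gr(J\cap U(\fl))=\gr J\cap S(\fl)$, and the graded ring
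\[
S=S(\fl)/(\gr J\cap S(\fl))
\]
is free over $o_K$. So $U(\fl)$ has a basis which lifts a homogeneous basis of $S(\fl)$ and contains a basis of $J$. The remaining basis vectors $e$ correspond to a homogeneous basis of $S$. The elements $p^{t\deg e}e$ form an orthonormal basis of $B_{m_1+t}$, which identifies $B_{m_1+t}$ with $\widehat S[1/p]$, where $\widehat S$ is the $p$-adic completion.

For $x,y\in\fl$ consider the operator
\[
T_{x,y}\colon B_{m_1+t}\to B_{m_1+t},\qquad v\mapsto p^t\bigl(yv+[x,v]\bigr).
\]
The commutator with $x$ does not raise degrees. So under our identification $T_{x,y}$ preserves $\widehat S$, and modulo $p^t$ it is multiplication by $y$.

Suppose that $y\in\fl\cap\fh$ is nonzero. The associated primes of $S[1/p]=\gr B$ are stable under the connected adjoint group. Each of them therefore meets $\fh$ in an ideal of $\fh$. Since $\fh$ is simple, the only one that can contain $y$ is the irrelevant ideal. Hence multiplication by $y$ is injective on $S$ in all degrees $\geq i_0$, for some $i_0$. The $p$-power torsion of the noetherian ring $S/yS$ is killed by some $p^a$. It follows that
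\[
\|yv\|\geq p^{-a}\|v\|
\]
for all $v$ in the closed span of the degrees $\geq i_0$ in $\widehat S[1/p]$. This span has finite codimension. The same inequality holds on it for $T_{x,y'}$ whenever $t>a$ and $y'\in y+p^{a+1}\fl$. For such $t$ and $y'$, the kernel of $T_{x,y'}$ is thus finite-dimensional.

Now let $h_0\neq1$. Pick $x\in\fl\cap\fh$ with $y=h_0^{-1}(x)-x\neq0$. By the above, there are a neighbourhood of $h_0$ and a bound $m_0$ such that
\begin{equation}\label{twisted}
\dim\{v\in B_m: h^{-1}(x)v=vx\}<\infty
\end{equation}
for all $h$ in this neighbourhood and all $m\geq m_0$. Finitely many such neighbourhoods cover the compact set $H\setminus H'$. So for large $m$, each $h\notin H'$ satisfies \eqref{twisted} for some $x$.

Let $\psi\colon E\to B_m\delta_h$ be a bimodule map, and put $x'=h^{-1}(x)$. If $w\in E$ commutes with $x'$ and $\psi(w)=v\delta_h$, then $x'v=vx$. By \eqref{twisted} it is enough to show that such $w$ form an infinite-dimensional space. Under the adjoint action, $E$ is an infinite direct sum of finite-dimensional simple modules with weights in the root lattice. Each summand has the weight $0$. So every semisimple element of $\fg$ has determinant zero on it, and by Zariski density so does $x'$. Thus $x'$ has a nonzero kernel on each summand.
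\end{proof}

\subsection{The smallest closed ideal}

The left ideal $DJ$ is finitely generated, hence closed. It is two-sided, because $J$ is $H$-stable and the $\delta_h$ span a dense subspace of $D$. The proof below follows the pattern of the classical results on crossed products by outer automorphisms \cite{Pa}, with Lemma \ref{outer} supplying the outerness.

\begin{thm}\label{control}
Every closed two-sided ideal of $D$ that strictly contains $DJ$ contains $DJ^+$.
\end{thm}
\begin{proof}
Put $A=D/DJ$. By \eqref{crossed} we have $A_m=\bigoplus_{h\in H/H_m}B_m\delta_h$. Let $I$ be a nonzero closed two-sided ideal of $A$, and put $I_m=A_mI$. As $I=\varprojlim I_m$, it suffices to show that $I_q$ contains the image of $E$ whenever $I_q\neq0$.

Put $l=q+c$, with $c$ as in Lemma \ref{algebraic}. Choose $m\geq l$ so large that Lemma \ref{outer} applies with $H'=H_l$. We have a decomposition $A_{m+c}=A'\oplus A''$ of $B_{m+c}$-bimodules, where $A'$ collects the summands with $h\in H_l$ and $A''$ the others. Let $p'$ and $p''$ be the two projections, let $N=I_{m+c}$, and put
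\[
Q=p'(N)/(N\cap A')\cong p''(N)/(N\cap A'').
\]

We claim that the left module $B_m\otimes_{B_{m+c}}Q$ is killed by $E$. The bimodule $Q$ is a subquotient of both $A'$ and $A''$. By the Schreier refinement theorem it has a finite filtration with factors of the form
\[
(\fc_1/\fc_2)\delta_g\cong(\fc_3/\fc_4)\delta_h,\qquad g\in H_l,\quad h\notin H_l,
\]
where the $\fc_i$ are two-sided ideals of $B_{m+c}$. By flatness, $B_m\otimes Q$ is filtered by the $(B_m,B)$-bimodules
\[
(B_m\fc_1/B_m\fc_2)\delta_g\cong(B_m\fc_3/B_m\fc_4)\delta_h .
\]
Suppose that one of these is not killed by $E$ on the left. Lemma \ref{algebraic} then gives $B_m\fc_2=B_m\fc_4=0$ and $E\subseteq B_m\fc_1$. Here $B\to B_m$ is injective, by the basis constructed in the proof of Lemma \ref{outer}. We obtain an injective bimodule map $E\delta_g\to B_m\delta_h$, hence one from $E$ to $B_m\delta_{hg^{-1}}$. This contradicts Lemma \ref{outer}. Since $E^2=E$, the claim follows.

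The transition map $\theta\colon A_{m+c}\to A_l$ sends $A'$ into $B_l$. Put
\[
\fc=B_l\,\theta(p'(N)),\qquad\fb=B_l\,\theta(N\cap A')\subseteq\fc\cap I_l .
\]
These are closed left ideals stable under right multiplication by $B$, so they are two-sided ideals of $B_l$. The module $\fc/\fb$ is a quotient of $B_l\otimes_{B_m}(B_m\otimes Q)$. As $EB_l\subseteq B_lE$, the claim gives $E\fc\subseteq\fb$.

Every $\nu\in N$ equals $\sum_hp'(\nu\delta_h^{-1})\delta_h$, where $h$ runs over representatives of $H/H_l$. Since $N$ has nonzero image in $A_q$, so has $p'(N)$. In other words $B_q\fc\neq0$, and Lemma \ref{algebraic} shows that $B_q\fc$ contains the image of $E$. In $A_q$ we therefore have
\[
E=E^2\subseteq EB_q\fc\subseteq B_qE\fc\subseteq B_q\fb\subseteq I_q.\qedhere
\]
\end{proof}

\section{Consequences for admissible representations}

We keep the notation of the previous section, but $\fg$ need not be split. For a locally analytic representation $V$, let $V^{\mathrm{fin}}$ be the space of vectors that generate a finite-dimensional $U$-module.

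\begin{thm}\label{criterion}
Let $V$ be an admissible locally analytic representation of $H$ that is killed by an ideal of finite codimension in $Z$. Then $V^{\mathrm{fin}}$ is a closed subrepresentation, and $V$ is strongly admissible if and only if $V^{\mathrm{fin}}$ is.
\end{thm}
\begin{proof}
All the assertions can be checked after a finite extension of $K$, so we assume that $\fg$ is split. The dual $M$ of $V$ is a coadmissible $D$-module, killed by an ideal $\fz\subset Z$ of finite codimension. For a two-sided ideal $J\supseteq\fz U$ of $U$, put $M_J=M/\overline{JM}$. This is a coadmissible module over $D/DJ$.

Only finitely many finite-dimensional simple $U$-modules are killed by $\fz$. By complete reducibility, the intersection $J_0$ of their annihilators is the smallest ideal of finite codimension containing $\fz$. So $V^{\mathrm{fin}}$ is the annihilator of $J_0M$ in $V$. It is closed, with dual $M_{J_0}$. This proves the first assertion and the ``only if'' part.

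Conversely, assume that $M_{J_0}$ is finitely generated. We show by noetherian induction on $J$ that $M_J$ is generically $b$-generated for all large $b$. The case $J=\fz U$ then finishes the proof, by Lemma \ref{baire}.

Suppose first that $J$ has finite codimension. Then $M_J$ is a quotient of $M_{J_0}$, so it has $b$ generators for large $b$. Each $(M_J)_n$ is finite-dimensional, and its generating $b$-tuples form a nonempty Zariski open set. They are therefore dense. The map $M_J\to(M_J)_n$ is surjective and open, so $\Gen_n(M_J)$ is dense.

Suppose next that $J$ is proper and not prime. Then $J\supseteq J_1J_2$ for some ideals $J_1,J_2\supsetneq J$. For large $b$, the preimages of $\Gen_n(M_{J_1})$ and $\Gen_n(M_{J_2})$ in $M_J^b$ are open and dense for all $n$. Take a tuple in their intersection, and let $C$ be the quotient of $(M_J)_n$ by the submodule it generates. Then $C=D_{(n)}J_1C=D_{(n)}J_2C$, and hence $C=D_{(n)}J_1J_2C=0$.

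Finally let $J$ be prime of infinite codimension. By Theorem \ref{control}, the algebra $A=D/DJ$ satisfies \eqref{heart} with $\fa=DJ^+/DJ$. We have $M_J/\overline{\fa M_J}=M_{J^+}$, to which the induction hypothesis applies. Theorem \ref{general} with $s=\dim\fh$ completes the induction.
\end{proof}

\begin{cor}
Let $\fz\subset Z$ be an ideal of finite codimension that kills no nonzero finite-dimensional $\fg$-module. Then every coadmissible $D/D\fz$-module is finitely presented, and $D/D\fz$ is left coherent.
\end{cor}
\begin{proof}
Here $V^{\mathrm{fin}}$ is always zero. Apply Theorem \ref{criterion} to a module and then to its module of relations.
\end{proof}

\begin{thm}\label{strong}
Let $F$ be a finite extension of $\mathbb Q_p$, and let $G$ be the group of $F$-points of a connected reductive group whose adjoint group is $F$-simple. Every admissible locally $\mathbb Q_p$-analytic representation of $G$ over $K$ that is topologically of finite length is strongly admissible. This includes the locally $F$-analytic ones.
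\end{thm}
\begin{proof}
Finite generation is preserved by extensions, so let $V$ be topologically irreducible. Let $\fh$ be the Lie algebra of the derived group. It is simple over $\mathbb Q_p$. For small $\fh_0$ we may view $H$ as a subgroup of $G$. Then $H\times C_0$ is open in $G$ for a compact open subgroup $C_0$ of the centre $C$ of $G$.

By the theorem of Dospinescu and Schraen \cite{DS}, every continuous $G$-endomorphism of an irreducible admissible locally analytic representation is algebraic over $K$. The algebra $Z$ is finitely generated, and the group $C$ is topologically finitely generated. So both act on $V$ through a finite extension of $K$. In particular $D(H\times C_0,K)$ acts on the dual of $V$ through a quotient $D\otimes_KK'$ with $K'/K$ finite. Hence $V$ is admissible as a representation of $H$ \cite[Lemma 3.8]{ST03}, and Theorem \ref{criterion} applies.

The closed subspace $V^{\mathrm{fin}}$ is $G$-stable. If it is zero, we are done. Otherwise $V=V^{\mathrm{fin}}$, and we reduce to the known case of smooth representations. The dual of $V$ is now a projective limit of finite-dimensional spaces. So every subspace of $V$ is closed, and $V$ is a simple $K[G]$-module.

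Let $\widetilde G$ be the group of $F$-points of the simply connected cover of the derived group. Its image generates, together with $C$, a normal subgroup of finite index in $G$. As $C$ acts through a finite extension of $K$, Clifford's theorem shows that $V$ has finite length over $K[\widetilde G]$. This remains true after we enlarge $K$ so that $\fg$ is split. Then
\[
V=\bigoplus_WW\otimes_K\Hom_{\fg}(W,V),
\]
where $W$ runs over finitely many finite-dimensional simple $\fg$-modules. Each $W$ integrates to a representation of $\widetilde G$, and $\Hom_\fg(W,V)$ is a smooth representation of $\widetilde G$ of finite length. Such representations are strongly admissible by \cite[Prop.\ 2.2]{ST01}. Tensoring with $W$ preserves this property, because $W^*\otimes_KD$ with the diagonal action is a free $D$-module of finite rank.
\end{proof}

\begin{rem}
Our arguments rely on the noetherian Banach algebras $A_n$, so they say nothing about the complex analytic sheaf $\mathcal D^\infty$. We do not claim that the numerical bounds in Theorem \ref{chart} are optimal. The simplicity of $\fh$ was used in Lemma \ref{outer}, and we have not treated groups with several simple factors. We end with three questions that our results do not answer.
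\end{rem}

\begin{que}
Every left ideal of a Weyl algebra in characteristic zero has two generators \cite{St78}. Is the same true for the closed left ideals of $\Dcap(X)$ when $X$ is a chart?
\end{que}

\begin{que}
Does Theorem \ref{strong} hold for all connected reductive groups?
\end{que}

\begin{que}
In Theorem \ref{strong}, is the dual of the representation always finitely presented over the distribution algebra of a compact open subgroup?
\end{que}

\end{document}
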